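\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\vol}{\op{vol}}
\newcommand{\dv}{d\!\op{vol}}
\newcommand{\Ric}{\op{Ric}}
\newcommand{\tr}{\op{tr}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\svol}[2]{\vol(\underline B_{#2}^{#1})}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp Volume Space Form Rigidity]{Sharp Volume Space Form Rigidity Under Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
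Let $M$ be a compact $n$-manifold with $\Ric_M\ge (n-1)H$, $H=\pm1$ or $0$, and with bounded diameter. Suppose that every $\rho$-ball, lifted to its own universal cover, has at least $1-\epsilon$ times the maximal volume. Chen, Rong and Xu conjectured that for small $\epsilon$, $M$ is diffeomorphic and close to a space form of curvature $H$. We prove this conjecture in a sharp form. It suffices that $\epsilon\le c\rho^4$, and the distance to the space form is then at most $C\epsilon/\rho^2$. The first bound has the optimal order for $n\ge4$, and the second for $H=\pm1$. In particular, if $\Ric_M\ge n-1$, then the Gromov-Hausdorff distance from $M$ to the unit sphere is bounded linearly by the volume deficit. We also obtain the optimal linear rate in the almost maximal volume entropy rigidity.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Throughout the paper $(M,g)$ is a compact connected Riemannian $n$-manifold without boundary, $n\ge2$. If $\Ric_g\ge(n-1)H$, then no $\rho$-ball has larger volume than the $\rho$-ball $\underline B^H_\rho$ in the simply connected space form of curvature $H$. We determine how small the deficit in this inequality has to be for $M$ to be diffeomorphic to a space form, and how far $M$ can then be from that space form.

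The model result is the volume sphere theorem. The closeness in it is due to Colding, the diffeomorphism to Cheeger-Colding, and the power rate to Aubry.

\begin{theorem}[\cite{Co,CC2,Au}]\label{t:sphere}
There are $\epsilon(n),C(n),\beta(n)>0$ such that if $\Ric_g\ge n-1$ and $\vol(M)\ge(1-\epsilon)\vol(S^n_1)$ with $\epsilon\le\epsilon(n)$, then $M$ is diffeomorphic to $S^n_1$ and $d_{GH}(M,S^n_1)\le C(n)\epsilon^{\beta(n)}$.
\end{theorem}

Since space forms may collapse, a statement covering all of them should measure volume on a covering space. Let $(U^*_\rho,x^*)\to(B_\rho(x),x)$ be the Riemannian universal cover. Following Chen-Rong-Xu \cite{CRX1}, we call $\vol(B_\rho(x^*))$ the local rewinding volume, and we consider the condition
\begin{equation}\label{e:hyp}
\Ric_g\ge(n-1)H,\qquad \frac{\vol(B_\rho(x^*))}{\svol H\rho}\ge1-\epsilon\quad\text{for all }x\in M.
\end{equation}
Let $\tilde M$ be the universal cover of $M$, and let $h(M)=\lim_{R\to\infty}R^{-1}\ln\vol(B_R(\tilde p))$, $\tilde p\in\tilde M$, be the volume entropy. If $\Ric_g\ge-(n-1)$, then $h(M)\le n-1$, and by Ledrappier-Wang \cite{LW} equality characterizes hyperbolic manifolds. As usual, $\Psi(\epsilon|\cdots)$ denotes a function that tends to $0$ with $\epsilon$ when the other parameters are fixed.

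\begin{theorem}[{\cite[Theorems A-D]{CRX1}}]\label{t:crx}
Let $H=\pm1$ or $0$ and $\op{diam}(M)\le d$.

\noindent{\rm(i)} If \eqref{e:hyp} holds, $\vol(B_1(\tilde p))\ge v>0$ and $\epsilon\le\epsilon(n,\rho,d,v)$, then $M$ is diffeomorphic to a space form of curvature $H$ by a $\Psi(\epsilon|n,\rho,d,v)$-isometry. For $H=0$, $g$ is flat.

\noindent{\rm(ii)} If $\Ric_g\ge-(n-1)$, $h(M)\ge n-1-\epsilon$ and $\epsilon\le\epsilon(n,d)$, then $M$ is diffeomorphic to a hyperbolic manifold by a $\Psi(\epsilon|n,d)$-isometry.
\end{theorem}

Conjecture 0.15 of \cite{CRX1} asserts that the non-collapsing condition $\vol(B_1(\tilde p))\ge v$ in (i) is superfluous; see also \cite[\S3.2]{HRW}. It was verified for Einstein manifolds in \cite{CRX1} (see also \cite{SX}), and under an additional upper bound on Ricci curvature in \cite{CRX2}. Part (ii) was extended to RCD spaces and to integral Ricci curvature bounds in \cite{CX}.

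Our first three theorems prove the conjecture, with sharp dependence on $\epsilon$ and $\rho$. Put
$$m=4\quad\text{if }n\ge4,\qquad m=2\quad\text{if }n=2,3.$$

\begin{thmA}
There are $c(n),C(n)>0$ with the following property. If $(M,g)$ satisfies \eqref{e:hyp} with
$$H=1,\qquad 0<\rho\le1,\qquad 0\le\epsilon\le c(n)\rho^m,$$
then $M$ carries a smooth metric $\bar g$ of constant curvature $1$ such that
$$\sup_{M\times M}|d_g-d_{\bar g}|\le C(n)\frac{\epsilon}{\rho^2}.$$
\end{thmA}

\begin{thmB}
There are $c(n,d),C(n,d)>0$ with the following property. If $(M,g)$ satisfies \eqref{e:hyp} with
$$H=-1,\qquad \op{diam}(M)\le d,\qquad 0<\rho\le1,\qquad 0\le\epsilon\le c(n,d)\rho^m,$$
then $M$ carries a smooth hyperbolic metric $\bar g$ such that
$$\sup_{M\times M}|d_g-d_{\bar g}|\le C(n,d)\frac{\epsilon}{\rho^2}.$$
\end{thmB}

\begin{thmC}
There is $c(n)>0$ such that if $(M,g)$ satisfies \eqref{e:hyp} with
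$$H=0,\qquad \op{diam}(M)\le d,\qquad 0<\rho\le d,\qquad 0\le\epsilon\le c(n)(\rho/d)^m,$$
then $g$ is flat.
\end{thmC}

The upper bounds on $\rho$ lose nothing, because \eqref{e:hyp} implies the same condition at every smaller radius (Section 1.a). The rate in Theorem A improves on what was known already for the sphere: one can take $\beta(n)=1$ in Theorem \ref{t:sphere}.

\begin{corollary}\label{c:sphere}
Every compact $n$-manifold with $\Ric_g\ge n-1$ satisfies
$$d_{GH}(M,S^n_1)\le C(n)\left(1-\frac{\vol(M)}{\vol(S^n_1)}\right).$$
\end{corollary}

For the volume entropy we also get a linear rate.

\begin{thmD}
There are $c(n,d),C(n,d)>0$ such that if
$$\Ric_g\ge-(n-1),\quad \op{diam}(M)\le d,\quad h(M)\ge n-1-\epsilon,\quad 0\le\epsilon\le c(n,d),$$
then $M$ carries a smooth hyperbolic metric $\bar g$ with $\sup_{M\times M}|d_g-d_{\bar g}|\le C(n,d)\epsilon$.
\end{thmD}

These results rest on a smoothing theorem which needs no bound on the diameter. For any metric, put
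$$E=\Ric-(n-1)Hg,\qquad \sigma=\tr E,\qquad Z=\op{Rm}-H\,\mathbb I_g,$$
where $\mathbb I_g$ is the algebraic curvature tensor of constant sectional curvature $1$.

\begin{thmE}
There are $\epsilon_0(n),\tau(n),C(n)>0$ with the following property. If $(M,g)$ satisfies \eqref{e:hyp} with $H\in\mathbb R$, $|H|\rho^2\le1$ and $0\le\epsilon\le\epsilon_0$, then the normalized Ricci flow
\begin{equation}\label{e:flow}
\partial_tg(t)=-2E(g(t)),\qquad g(0)=g,
\end{equation}
exists on $[0,\tau\rho^2]$ and satisfies $|Z(g(t))|\le C\epsilon^{2/m}/t$ there.
\end{thmE}

\begin{remark}[The exponent $m$ is optimal]
Let $n\ge4$. On a compact Einstein manifold with $\Ric=(n-1)Hg$, the Taylor expansion of the volume of small balls gives \eqref{e:hyp} with $\epsilon=O(\rho^4)$ as $\rho\to0$. Such metrics exist on $S^2\times S^{n-2}$, on $K3\times T^{n-4}$, and on the product of a hyperbolic surface with a hyperbolic $(n-2)$-manifold, for $H=1,0,-1$ respectively. None of these manifolds is diffeomorphic to a space form.

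Let $n\le3$. Then $S^2\times T^{n-2}$ (for $H=0$) and the flat torus (for $H=-1$) satisfy \eqref{e:hyp} with $\epsilon=O(\rho^2)$. In these dimensions Theorem A holds for every $\epsilon$: $M$ is always a spherical space form (by \cite{Ha1} if $n=3$), and the estimate is trivial for $\epsilon\ge c\rho^2$.
\end{remark}

\begin{remark}[The rates are optimal]
For small $s>0$, the sphere of curvature $1+s$ satisfies \eqref{e:hyp} with $H=1$ and $\epsilon\le Cs\rho^2$, and its diameter is at most $\pi-s$. If $g_0$ is hyperbolic and $n\ge3$, then $(1+s)g_0$ satisfies \eqref{e:hyp} with $H=-1$ and $\epsilon\le Cs\rho^2$, and its entropy is at least $n-1-Cs$. By Mostow rigidity, its diameter exceeds that of every hyperbolic metric on the same manifold by a fixed multiple of $s$. Thus the rates in Theorems A, B, D and Corollary \ref{c:sphere} cannot be improved.
\end{remark}

\begin{remark}
For $n\ge4$ the bound on the diameter cannot be dropped from Theorems B and D, because of the Gromov-Thurston manifolds (see \cite{CRX1}). Our proof does not make the dependence of the constants on $d$ explicit.
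\end{remark}

\begin{remark}
Ricci flow smoothing under conditions on covering spaces has been developed in \cite{DWY,CRX2,HKRX,HW}. Without an upper Ricci bound, Perelman's pseudo-locality \cite{Pe} gives $|\op{Rm}|\le\alpha/t$ for a small $\alpha$ and a short time. Such a bound does not detect the value of $H$. Theorem E measures curvature against the model, and at $t=\tau\rho^2$ it gives $|Z|\le C(\epsilon/\rho^m)^{2/m}$. Its proof does not use pseudo-locality.
\end{remark}

Here is an outline of the proofs. Assume a priori that $|Z|\le\kappa/t$ for $0<t\le1$, with $\kappa$ and $|H|$ small, and pull the flow back by an exponential map of $g(1)$. This removes any collapsing. In the resulting chart $g(0)$ need not be $C^0$-close to the model metric, but it is $L^p$-close. Here we follow an idea of Lee-Naber-Neumayer \cite{LNN}, that the scalar curvature equation controls $\iint|E|^2$. We then estimate the \emph{linearized} curvature of $g(0)$ as a distribution (Theorem \ref{t:lin}). Up to errors almost quadratic in $\kappa$, the linearization of $Z$ is $O(\sqrt\epsilon)$, and the linearization of $E$ is a non-negative measure of mass $O(\epsilon)$. The heat equation turns these weak bounds into pointwise bounds which improve the a priori assumption. This proves Theorem E and the estimate $|E|\le C\epsilon/t$.

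Integrating $|E|\le C\epsilon/t$ in time would lose a logarithm in the distance estimate. We avoid the loss by an approximate Harnack inequality (Lemma \ref{l:harnack}), in the spirit of the linear Harnack inequality of Chow-Hamilton \cite{CH}. It bounds $E(\gamma',\gamma')$ along a geodesic $\gamma$ by $\partial_t(t\sigma)$ plus a derivative along $\gamma$.

Section 1 collects the tools that we quote. Section 2 contains the analysis in charts. Theorems E and C are proved in Section 3, Theorems A and B in Section 4, and Theorem D in Section 5.

\section{Preliminaries}

Unless stated otherwise, $C$ denotes a positive constant depending only on $n$, which may change from line to line.

\subsection*{a. Ricci curvature bounded below}

Let $\op{sn}$ solve $\op{sn}''+H\op{sn}=0$, $\op{sn}(0)=0$, $\op{sn}'(0)=1$, and let $\op{md}(r)=\int_0^r\op{sn}$. If $E\ge0$, then $u=\op{md}(d(z,\cdot))$ satisfies
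\begin{equation}\label{e:lap}
|\nabla u|^2+Hu^2-2u=0\ \text{ a.e.},\qquad (\Delta+nH)u\le n\ \text{ as distributions}.
\end{equation}
We also use the Bishop-Gromov comparison, the local Sobolev, Poincar\'e and mean value inequalities, the Cheng-Yau gradient estimate, and the cut-off functions and segment inequality of Cheeger-Colding; see \cite{CC1,Ch,Li}. These results are local. They hold on an incomplete manifold if a suitably larger concentric ball is relatively compact.

Closed balls of radius $r<\rho$ about $x^*\in U^*_\rho$ are compact. Hence \eqref{e:hyp} gives
\begin{equation}\label{e:smallr}
\vol(B_r(x^*))\ge(1-\epsilon)\svol Hr,\qquad 0<r\le\rho .
\end{equation}
The $r$-ball about the base point of $U_r^*$ maps onto the $r$-ball about a lift of $x$ in any Riemannian cover of $B_\rho(x)$ or of $M$. So the local rewinding volume is at least the volume of any such ball. In particular, \eqref{e:hyp} passes to smaller radii.

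\subsection*{b. The normalized Ricci flow}

The flow \eqref{e:flow} becomes the Ricci flow after multiplying the metric by $e^{-2(n-1)Ht}$ and changing the time variable. The parabolic rescaling which takes $[0,T]$ to $[0,1]$ replaces $H$ by $TH$ and $\rho$ by $\rho/\sqrt T$. It preserves $\epsilon$, $t|Z|$ and $t|E|$. The evolution equations \cite{Ha1} read
\begin{gather}
\partial_t\sigma=\Delta\sigma+2|E|^2+2(n-1)H\sigma,\qquad \partial_t\dv_t=-\sigma\,\dv_t,\label{e:sigma}\\
(\partial_t-\Delta)\cT=Z*\cT+H*\cT\qquad(\cT=E\text{ or }Z),\label{e:T}\\
|\partial_tZ|\le C\big(|\nabla^2E|+(|Z|+|H|)|E|\big),\label{e:ZE}
\end{gather}
where $*$ denotes universal linear combinations of products and contractions with the metric. Thus $\sigma\ge0$ is preserved, and then $\dv_t$ is non-increasing. The maximum principle gives
\begin{equation}\label{e:max}
\frac d{dt}\sup_M|\cT|\le C\Big(\sup_M|Z|+|H|\Big)\sup_M|\cT|,
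\end{equation}
and the flow continues as long as $Z$ stays bounded. If $|Z|+|H|\le4/t$ on $M\times[t/2,t]$, then the Bernstein-Shi estimates (see \cite{Ha2}), applied to the linear equation \eqref{e:T}, give
\begin{equation}\label{e:shi}
\sup_M|\nabla^k\cT|(t)\le C(n,k)\,t^{-k/2}\sup_{M\times[t/2,t]}|\cT| .
\end{equation}

From now on $d_t$ and $B_t(z,r)$ denote distances and balls of $g(t)$. We use the Hamilton-Perelman distance estimate in the local form of Simon-Topping, rewritten for \eqref{e:flow}.

\begin{lemma}[{\cite[Lemma 8.3]{Pe}, \cite[Corollary 3.3]{ST}}]\label{l:shrink}
Let $g(t)$, $t\in[0,1]$, solve \eqref{e:flow} on a possibly incomplete manifold, with $|H|\le1$ and $|Z|\le\kappa/t$. If $B_0(z,r)$ is relatively compact, then
$$B_0(z,r)\supset B_t\Big(z,\ e^{-C|H|t}r-C\sqrt{(\kappa+|H|)t}\Big).$$
\end{lemma}

\subsection*{c. Metrics of almost constant curvature}

The next lemma is a standard consequence of infinitesimal rigidity. We include the proof because the constant must be uniform over all spherical space forms.

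\begin{lemma}\label{l:rigid}
Let $H=1$, or let $H=-1$ and $\op{diam}(M,\hat g)\le D$. There are $s=s(n)$ and $c,C>0$, depending on $n$ (and on $D$ if $H=-1$), such that if $\|Z(\hat g)\|_{C^s}\le c$, then $M$ has a smooth metric $\bar g$ of constant curvature $H$ with
$$\|\hat g-\bar g\|_{C^{10}(\bar g)}\le C\|E(\hat g)\|_{C^s(\hat g)}.$$
\end{lemma}

\begin{proof}
If $n=2$ and $H=-1$, write $\hat g=e^{2u}\bar g$ with $\bar g$ hyperbolic. The maximum principle gives $|u|\le C\sup|E|$, and Schauder estimates finish the proof.

In the other cases put $s=n+20$. It suffices to prove the assertion, with a uniform $C$, along a subsequence of any sequence $(M_i,\hat g_i)$ with $\|Z\|_{C^s}\to0$. Let $X_i=\tilde M_i$ if $H=1$ and $X_i=M_i$ if $H=-1$. The diameter of $X_i$ is bounded. Its injectivity radius is bounded below, by Klingenberg's estimate if $H=1$, and by the Heintze-Margulis lemma and Cheeger's estimate if $H=-1$ (see \cite{CE,BGS}). By Cheeger-Gromov compactness we may assume that $X_i=X$, and that $\hat g_i\to g_\infty$ in $W^{s,2}$, where $g_\infty$ has constant curvature $H$.

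Ebin's slice theorem \cite{Eb} gives a submanifold $\mathcal S$ of the $W^{s,2}$ metrics, passing through $g_\infty$ with tangent space $\{\op{div}\xi=0\}$, with two properties. After pulling back by $W^{s+1,2}$ diffeomorphisms, $\hat g_i\in\mathcal S$ and still $\hat g_i\to g_\infty$. Moreover, every isometry of a metric in $\mathcal S$ is an isometry of $g_\infty$. In particular, $g_\infty$ descends to $M_i$.

The linearization $E'$ of $E$ at $g_\infty$ is injective on $\{\op{div}\xi=0\}$. Indeed, the trace of $E'(\xi)=0$ is $(\Delta+(n-1)H)\tr\xi=0$. This forces $\tr\xi=0$, since $n-1$ is not an eigenvalue on $S^n_1$. Then $\nabla^*\nabla\xi+2H\xi=0$, so $\xi=0$ if $H=1$. If $H=-1$ and $n\ge3$, we use Koiso's inequality $\int|\nabla\xi|^2\ge n\int|\xi|^2$ for trace-free, divergence-free $\xi$ (see \cite[12.H]{Be}). The operator $(E',\op{div})$ has injective symbol, so $\|\xi\|_{W^{s,2}}\le C\|E'(\xi)\|_{W^{s-2,2}}$ on $T_{g_\infty}\mathcal S$. Hence, for $i$ large,
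$$\|\hat g_i-g_\infty\|_{W^{s,2}}\le C\|E(\hat g_i)\|_{W^{s-2,2}}.$$
If $E(\hat g_i)=0$, take $\bar g=\hat g_i$. Otherwise, approximate the diffeomorphism from $M_i$ to the space form in $C^{11}$ by a smooth one, and pull back $g_\infty$.
\end{proof}

In negative curvature, the volume entropy equals the topological entropy of the geodesic flow \cite{Ma}. It is a $C^1$ function of the metric in the $C^{10}$ topology \cite{KKPW,Con}. Its differential at a hyperbolic metric is $\xi\mapsto-\frac{n-1}{2n\vol(M)}\int\tr\xi$ \cite{KKW}. For $H=-1$, the differential of $\int\sigma$ at such a metric is $\xi\mapsto(n-1)\int\tr\xi$. This gives the following.

\begin{lemma}\label{l:entropy}
Let $\bar g_i$ be a smoothly convergent sequence of hyperbolic metrics on $M$, and let $\|\hat g_i-\bar g_i\|_{C^{10}}=O(\epsilon_i)$ with $\epsilon_i\to0$. Then, with $H=-1$,
$$h(M,\hat g_i)=n-1-\frac1{2n\vol(M,\bar g_i)}\int_M\sigma(\hat g_i)\,\dv_{\bar g_i}+o(\epsilon_i).$$
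\end{lemma}

\section{Charts, The Linearized Curvature and The Heat Equation}

In this section $g(t)$, $t\in[0,1]$, is a solution of \eqref{e:flow} on $M$ such that
\begin{equation}\label{e:star}
E(g(0))\ge0,\qquad |Z|\le\frac\kappa t,\qquad 0<\kappa\le c(n),\qquad |H|\le c(n).
\end{equation}
The constant $c(n)$ will be decreased finitely many times. We put
$$\lambda=\kappa^{0.9},\qquad t_0=\kappa^{6n+6}.$$

\subsection*{a. Charts}

Let $D_r(z)$ be the Euclidean ball in $\mathbb R^n$, and $D_r=D_r(0)$. On the model space we use the coordinates $x=\op{sn}(r)\omega$, where $(r,\omega)$ are polar coordinates. The model metric $g_H$ then satisfies
$$g_H^{ab}=\delta^{ab}-Hx^ax^b,\qquad \op{Hess}x^a+Hx^ag_H=0 .$$
On $D_{1000}$ it is as close to the Euclidean metric as we wish. Objects belonging to $g_H$ carry the subscript $H$.

Given $q\in M$, identify $(T_qM,g(1))$ with $\mathbb R^n$. The \emph{chart at $q$} is the local diffeomorphism
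$$\Phi=\exp_q^{g(1)}\circ(\exp_0^{g_H})^{-1}:D_{1000}\to M.$$
It need not be injective. We denote $\Phi^*g(t)$ again by $g(t)$, and we put $\xi(t)=g(t)-g_H$. Distances and balls in a chart are those of the pulled back metrics. We write $\partial$ for coordinate derivatives and $\Gamma(t)$ for the connection of $g(t)$.

\begin{lemma}\label{l:chart}
For $0<t\le t'\le1$,
$$t^{C\kappa}g(1)\le g(t)\le t^{-C\kappa}g(1),\qquad |\Gamma(t)-\Gamma(t')|_{g(t)}\le C\kappa t^{-1/2}.$$
In a chart, $\dv_t\ge(1-C\kappa)\dv_H$ for all $t\in[0,1]$. If $L\ge1$ is fixed and $\kappa\le c(n,L)$, then
$$|\partial^k\xi(t)|\le C\lambda t^{-k/2}\qquad\text{for }\kappa^L\le t\le1,\ 0\le k\le6.$$
\end{lemma}

\begin{proof}
By \eqref{e:shi}, $|\nabla^kZ|+|\nabla^kE|\le C(n,k)\kappa t^{-1-k/2}$. Integrating $\partial_tg=-2E$ and $|\partial_t\Gamma|\le C|\nabla E|$ gives the first two estimates. The Jacobi equation of $g(1)$ differs from that of the model by terms linear in $Z$, so $\|\xi(1)\|_{C^6}\le C\kappa$. The volume estimate follows because $\dv_t\ge\dv_1$. For $t\ge\kappa^L$ we get $|\xi(t)|\le CL\kappa|\ln\kappa|\le\lambda$. Inductively, $|\partial_t\partial^k\xi|\le C\kappa t^{-1}(t^{-k/2}+|\partial^k\xi|)$, and we integrate backwards from $t=1$.
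\end{proof}

Next we show that short curves of $g(0)$ cannot leave a chart. The volume argument is modeled on that of Bamler-Wilking, as presented in \cite[Lemma 2.10]{CRX1}.

\begin{lemma}\label{l:balls}
{\rm(i)} On $M$ we have $d_t\le2d_0+2\sqrt t$ for $0<t\le1$.

\noindent{\rm(ii)} In a chart, $B_0(z,r)\subset D_{3r}(z)$ for $z\in D_{100}$ and $\sqrt{t_0}\le r\le100$.

\noindent{\rm(iii)} In a chart, $d_0(z,y)\le d_H(z,y)+C\lambda$ for $z\in D_{100}$ and $d_H(z,y)\le50$.
\end{lemma}

\begin{proof}
Let $(P_t)$ be the following statement: for every $q\in M$, every curve from $q$ of $g(0)$-length at most $\sqrt t$ lifts through $\exp_q^{g(t)}$ to a curve from $0$ in the ball of radius $2\sqrt t$. Since the flow is smooth, $(P_t)$ holds for small $t$. We show that $(P_{t/4})$ implies $(P_t)$. After rescaling, we may assume $t=1$.

In the chart at $q$, the metric $g(1/4)$ is close to the Euclidean one. By $(P_{1/4})$ and uniqueness of lifts, a curve in $M$ of $g(0)$-length at most $1/2$ starting at $\Phi(z)$, $z\in D_{900}$, lifts through $\Phi$ to a curve from $z$ in $D_2(z)$. Iterating, $B_0(0,10)\subset D_{40}$, so this ball is relatively compact.

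Suppose that $d_0(0,y)\le1$ and $|y|\ge3/2$. By Lemma \ref{l:shrink}, $B_0(0,1.2)$ contains the disjoint balls $B_1(0,1.2-\theta)$ and $B_1(y,0.2-\theta)$, where $\theta\to0$ as $\kappa+|H|\to0$. Since $\dv_0\ge\dv_1$, Bishop's inequality for $g(0)$ gives, after enlarging $\theta$,
$$(1.2-\theta)^n+(0.2-\theta)^n\le(1+\theta)\,1.2^n .$$
This is false for small $\theta$, and $(P_1)$ follows. Hence $(P_t)$ holds for all $t\in(0,1]$.

Subdividing curves gives (i). For $r\le1$, (ii) follows from $(P_{r^2})$ and Lemma \ref{l:chart}; for $r>1$ we subdivide again. Now Lemma \ref{l:shrink} applies in the chart with $t=t_0$, and together with Lemma \ref{l:chart} it gives (iii).
\end{proof}

By Lemma \ref{l:balls} and the Bishop-Gromov comparison, $C^{-1}r^n\le\vol_0(B_0(z,r))\le Cr^n$ for $z\in D_{100}$ and $r\le100$. So the tools of Section 1.a apply to $g(0)$ on $D_{20}$, with constants depending only on $n$.

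\subsection*{b. The initial metric is $L^p$-close to the model}

Put $\Lambda_t(x)=\int_0^t|E|(x,s)\,ds$. Then
\begin{equation}\label{e:Lam}
e^{-2\Lambda_t}g(s)\le g(t)\le e^{2\Lambda_t}g(s),\qquad 0\le s\le t.
\end{equation}
The following is a local and quantitative variant of estimates in \cite{LNN}.

\begin{lemma}\label{l:Lp}
Fix $1\le p<\infty$ and let $\kappa\le c(n,p)$. In a chart,
\begin{equation}\label{e:exp}
\int_{D_{500}}(e^{p\Lambda_t}-1)\,dx\le C(n,p)\,t^{1/3},\qquad 0<t\le1.
\end{equation}
Moreover, for all $s\in[0,1]$, the $L^p(D_{500},dx)$-norms of $g(s)-g_H$, $g(s)^{-1}-g_H^{-1}$ and $\dv_s/\dv_H-1$ are at most $C(n,p)\lambda$.
\end{lemma}

\begin{proof}
Let $\varphi=\psi^{20}$, where $0\le\psi\le1$ is a fixed cut-off function in $D_{1000}$ equal to $1$ on $D_{500}$. By Lemma \ref{l:chart},
$$|\Delta_{g(s)}\varphi|\le Cs^{-1/2-C\kappa}\varphi^{9/10},\qquad \int_{D_{1000}}\sigma\,\dv_s\le Cs^{-1-C\kappa}.$$
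Put $I(s)=1+\int\sigma\varphi\,\dv_s$. Since $\sigma\ge0$, H\"older's inequality gives
$$\int\sigma|\Delta\varphi|\,\dv_s\le Cs^{-3/5-C\kappa}I^{9/10}\le Cs^{-2/3}I.$$
By \eqref{e:sigma} and $\sigma\le C\kappa/s$,
$$I'(s)\ge2\int|E|^2\varphi\,\dv_s-C\big(\kappa s^{-1}+s^{-2/3}\big)I(s).$$
Since $I(1)\le C$, we get $I(s)\le Cs^{-C\kappa}$, and then $\int_{s/2}^s\int|E|^2\varphi\,\dv_{s'}\,ds'\le Cs^{-C\kappa}$. We have $dx\le2\dv_{s'}$. The Cauchy-Schwarz inequality and summation over dyadic intervals give
\begin{equation}\label{e:L1}
\int_{D_{500}}\Lambda_t\,dx\le Ct^{1/2-C\kappa}\le Ct^{1/3}.
\end{equation}

There is $C_0=C_0(n)$ with $\Lambda_t\le\Lambda_s+C_0\kappa\ln(t/s)$ for $s\le t$. Given $\ell\ge1$, take $s=te^{-(\ell-1)/(C_0\kappa)}$. Then $\{\Lambda_t>\ell\}\subset\{\Lambda_s>1\}$. By \eqref{e:L1}, this set has measure at most $Ct^{1/3}e^{-(\ell-1)/(3C_0\kappa)}$ in $D_{500}$. If $6C_0\kappa p\le1$, this bound and \eqref{e:L1} imply \eqref{e:exp}.

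Finally take $t=\kappa^{6p}$. By Lemma \ref{l:chart} and \eqref{e:Lam}, the three quantities in the statement are pointwise at most $C(\lambda+e^{C\Lambda_t}-1)$. By \eqref{e:exp}, with $Cp$ in place of $p$, $\|e^{C\Lambda_t}-1\|_{L^p}\le C(n,p)\kappa^2$.
\end{proof}

\subsection*{c. The linearized curvature of the initial metric}

Let $E'$ and $Z'$ be the linearizations of $E$ and $Z$ at $g_H$. They are second order operators with smooth, uniformly bounded coefficients. Since $E(g_H)=0$ and $Z(g_H)=0$, they annihilate every Lie derivative $\mathcal L_Yg_H$. For a distribution $U$ on $D_1$ put
$$\|U\|_{-k}=\sup\{\langle U,\varphi\rangle:\ \varphi\in C_c^\infty(D_1),\ \|\varphi\|_{C^k}\le1\}.$$
For tensors this is understood componentwise.

\begin{theorem}\label{t:lin}
In every chart there is a measure $\mu$ on $D_1$, with values in the non-negative symmetric matrices, such that
\begin{equation}\label{e:mu}
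\|E'(\xi(0))-\mu\|_{-3}\le C\lambda^2 .
\end{equation}
If $g(0)$ satisfies \eqref{e:hyp} with $\rho\ge10^4$, then also
\begin{equation}\label{e:weak}
\|E'(\xi(0))\|_{-3}\le C(\epsilon+\lambda^2),\qquad \|Z'(\xi(0))\|_{-3}\le C(\sqrt\epsilon+\lambda^2).
\end{equation}
\end{theorem}

\begin{proof}
In this proof $g=g(0)$ and $\xi=\xi(0)$, and $\nabla$, $\Delta$ refer to $g$. Lemma \ref{l:Lp} is used for finitely many exponents, depending only on $n$.

Let $z$ range over the $2n$ points $\pm e_a\in\mathbb R^n$. Let $\eta\ge0$ be the least number such that $\vol_0(B_0(z,20))\ge(1-\eta)\svol H{20}$ for all these $z$. By Lemmas \ref{l:chart} and \ref{l:balls}(iii),
$$\eta\le C\lambda.$$
If \eqref{e:hyp} holds with $\rho\ge10^4$, then also
$$\eta\le\epsilon .$$
Indeed, let $y=\Phi(z)$. By Lemma \ref{l:shrink} on $M$, the image of $\Phi$ lies in the $g$-ball of radius $\rho$ about $y$. As $D_{1000}$ is simply connected, $\Phi$ lifts to a local isometry $(D_{1000},z)\to(U^*_\rho,y^*)$. Geodesics of length $20$ from $z$ exist in the chart, so the lift maps $B_0(z,20)$ onto the $20$-ball about $y^*$. Now apply \eqref{e:smallr}.

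\emph{Step 1. Approximation of distance functions.} Let $u=\op{md}(d_0(z,\cdot))$. By \eqref{e:lap}, $\nu=n-(\Delta+nH)u$ is a non-negative measure. Integration by parts gives
$$\int(\op{md}(20)-u)_+\,d\nu=\int_{B_0(z,20)}F(d_0(z,\cdot))\,\dv_0,$$
where $F=n\op{sn}'\cdot(\op{md}(20)-\op{md})-\op{sn}^2$. The corresponding integral in the model is zero. The push-forward of $\dv_0$ to $[0,20]$ by $d_0(z,\cdot)$ is dominated by that of the model, and the two masses differ by at most $C\eta$. Since $D_6\subset B_0(z,8)$, we get $\nu(D_6)\le C\eta$.

Since $|H|$ is small, we can solve
$$(\Delta+nH)v=n\ \text{ in }D_6,\qquad w:=u-v\in W^{1,2}_0(D_6).$$
We claim that
\begin{equation}\label{e:W11}
\int_{D_6}(|w|+|\nabla w|)\,\dv_0\le C\eta .
\end{equation}
This follows by the method of Boccardo-Gallou\"et \cite{BG}. We have $-\Delta w=\nu+nHw$. Let $m_0=\nu(D_6)+n|H|\int|w|$, which we may assume to be positive. Put $W=|w|/m_0$ and $\vartheta=1/(2n)$. Testing the equation with $\op{sgn}(w)(1-(1+W)^{-\vartheta})$ gives
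$$\int|\nabla W|^2(1+W)^{-1-\vartheta}\le\vartheta^{-1}.$$
The Sobolev inequality with exponent $2n/(n-1)$, applied to $(1+W)^{(1-\vartheta)/2}-1$, gives $\int(1+W)^{1+\vartheta}\le C$. By the Cauchy-Schwarz inequality, $\int(|w|+|\nabla w|)\le Cm_0$. Absorbing the term $n|H|\int|w|$ proves \eqref{e:W11}.

The mean value inequality and the gradient estimate give $|v|+|\nabla v|\le C$ on $D_5$. By \eqref{e:lap} and \eqref{e:W11}, the function $|\nabla v|^2+Hv^2-2v$ has $L^1$-norm at most $C\eta$ on $D_5$. Bochner's formula reads
$$\tfrac12\Delta(|\nabla v|^2+Hv^2-2v)=|\op{Hess}v+(Hv-1)g|^2+E(\nabla v,\nabla v).$$
Integrating against a cut-off function with bounded Laplacian, as in \cite{CC1}, we obtain
\begin{equation}\label{e:hessv}
\int_{D_4}\Big(|\op{Hess}v+(Hv-1)g|^2+E(\nabla v,\nabla v)\Big)\dv_0\le C\eta .
\end{equation}

\emph{Step 2. Approximate coordinates.} Write $v_z$ for the function just constructed, and define
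\begin{gather*}
f^a=\tfrac12(v_{-e_a}-v_{e_a}),\qquad S^a=\op{Hess}f^a+Hf^ag,\\
P^{ab}=\langle\nabla f^a,\nabla f^b\rangle+Hf^af^b-\delta^{ab},\qquad \cB^{ab}=\langle S^a,S^b\rangle+E(\nabla f^a,\nabla f^b).
\end{gather*}
Then $(\Delta+nH)f^a=0$, and the matrix $\cB$ is non-negative. Bochner's formula and \eqref{e:hessv} give
\begin{equation}\label{e:P}
\Delta P^{ab}=2\cB^{ab},\qquad \int_{D_4}\tr\cB\,\dv_0\le C\eta .
\end{equation}
Moreover, $\nabla P^{ab}=S^a(\nabla f^b)+S^b(\nabla f^a)$. By the Poincar\'e inequality on the ball $B_0(0,1.1)$, which lies between $D_1$ and $D_4$, there is a constant symmetric matrix $P_0$ with
\begin{equation}\label{e:P0}
\int_{D_1}|P-P_0|\,dx\le C\sqrt\eta .
\end{equation}

Put $Y=f-x$. We claim that for any fixed $p\in(1,\infty)$,
\begin{equation}\label{e:Y}
\|Y\|_{W^{1,p}(D_4,dx)}\le C(n,p)\lambda .
\end{equation}
Let $\psi_0=(20-d_0(z,\cdot))_+$ and $\psi_H=(20-d_H(z,\cdot))_+$. Lemma \ref{l:balls} gives $\psi_0\ge\psi_H-C\lambda$. Lemma \ref{l:chart} and Bishop's inequality give
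$$\int\psi_0\,\dv_H\le(1+C\kappa)\int\psi_0\,\dv_0\le(1+C\kappa)\int\psi_H\,\dv_H.$$
Hence $\int|\psi_0-\psi_H|\,dx\le C\lambda$. In the model, the law of cosines gives
$$\op{md}(d_H(-e_a,x))-\op{md}(d_H(e_a,x))=2x^a.$$
With \eqref{e:W11} and $\eta\le C\lambda$, we get $\int_{D_6}|Y|\,dx\le C\lambda$.

Subtracting the weak forms of $(\Delta+nH)f=0$ and $(\Delta_H+nH)x=0$, we find
$$(\Delta_H+nH)Y=\op{div}_HV_1+V_0\quad\text{on }D_5,$$
with $|V_1|\le C\big|\sqrt{\det g}\,g^{-1}-\sqrt{\det g_H}\,g_H^{-1}\big|\,|\partial f|$ and $|V_0|\le C\big|\sqrt{\det g}-\sqrt{\det g_H}\big|$. Since $|\partial f|\le C|g|^{1/2}$, Lemma \ref{l:Lp} bounds $V_0$ and $V_1$ in $L^p$ by $C(n,p)\lambda$. The interior $W^{1,p}$ estimate for $\Delta_H$ proves \eqref{e:Y}. In particular, $|Y|\le C\lambda$ on $D_4$.

\emph{Step 3. Linearization.} Regard $Y$ as a vector field, and put $\hat\xi=\xi-\mathcal L_Yg_H$. Then $Z'(\hat\xi)=Z'(\xi)$ and $E'(\hat\xi)=E'(\xi)$. We raise and lower indices with $g_H$. Expand $P^{ab}=g^{ij}\partial_if^a\partial_jf^b-g_H^{ab}(f)$ in $\xi$ and $Y$. The linear term is $-\hat\xi^{ab}$. By Lemma \ref{l:Lp}, \eqref{e:Y} and H\"older's inequality,
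\begin{equation}\label{e:Pxi}
\|P^{ab}+\hat\xi^{ab}\|_{L^1(D_4,dx)}\le C\lambda^2,\qquad \|P\|_{L^4(D_4,dx)}\le C\lambda .
\end{equation}
For the vector field $X=\frac12P_0x$ one computes $(\mathcal L_Xg_H)^{ab}=P_0^{ab}$, so $Z'(P_0)=0$. Thus \eqref{e:P0} and \eqref{e:Pxi} give
$$\|Z'(\xi)\|_{-2}\le C(\sqrt\eta+\lambda^2),$$
which implies the second estimate in \eqref{e:weak}.

To treat $E'$, let $\hat g$ be any metric on $D_4$ and put $\Theta^a(\hat g)=(\Delta_{\hat g}+nH)x^a$. Form $P$ and $\cB$ from $(\hat g,x)$ in place of $(g,f)$. Bochner's formula then becomes
$$\tfrac12\Delta_{\hat g}P^{ab}=\cB^{ab}+\op{Sym}\big(\langle\nabla x^a,\nabla\Theta^b\rangle-Hx^a\Theta^b\big).$$
At $\hat g=g_H$ the quantities $P$, $S$, $E$ and $\Theta$ vanish. Linearizing this identity in the direction $\hat\xi$ gives
\begin{equation}\label{e:linB}
E'(\hat\xi)^{ab}=-\tfrac12\Delta_H(\hat\xi^{ab})-\op{Sym}\big(\langle\nabla x^a,\nabla\Theta'(\hat\xi)^b\rangle_H-Hx^a\Theta'(\hat\xi)^b\big),
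\end{equation}
where $\Delta_H$ acts on each component as a function. By diffeomorphism invariance, $\Theta'(\hat\xi)=\Theta'(\xi)+(\Delta_H+nH)Y$. This is the linear part of the equation $(\Delta+nH)f=0$. Expanding the weak form of that equation, and using Lemma \ref{l:Lp} and \eqref{e:Y} for the remainder, we get $\|\Theta'(\hat\xi)\|_{-1}\le C\lambda^2$.

We return to $P$ and $\cB$ formed from $(g,f)$. Let $\varphi\in C_c^\infty(D_1)$ with $\|\varphi\|_{C^3}\le1$. On $D_4$, the function $\varphi\circ f$ is supported in $D_2$, and
$$\Delta(\varphi\circ f)=(\Delta_H\varphi)\circ f+P^{cd}\,(\partial_c\partial_d\varphi)\circ f=\Delta_H\varphi+O(|Y|+|P|).$$
By \eqref{e:linB}, \eqref{e:Pxi}, Lemma \ref{l:Lp} and \eqref{e:P},
\begin{align*}
\int E'(\xi)^{ab}\varphi\,\dv_H&=\frac12\int P^{ab}\Delta_H\varphi\,\dv_H+O(\lambda^2)\\
&=\frac12\int_{D_2}P^{ab}\Delta(\varphi\circ f)\,\dv_0+O(\lambda^2)\\
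&=\int_{D_2}\cB^{ab}\,(\varphi\circ f)\,\dv_0+O(\lambda^2).
\end{align*}
Let $\mu$ be the push-forward $f_*(\cB\,\dv_0|_{D_2})$, with indices lowered and divided by $\sqrt{\det g_H}$. Then \eqref{e:mu} holds. By \eqref{e:P}, $\mu$ has mass at most $C\eta$. This gives the first estimate in \eqref{e:weak}.
\end{proof}

\subsection*{d. Reduction to the Euclidean heat equation}

Let $K_t$ be the Euclidean heat kernel. Fix a non-negative $\chi\in C_c^\infty(D_1)$ which equals $1$ on $D_{1/2}$, and put $N=n+10$.

\begin{lemma}\label{l:heat}
Let $\cT=E$ or $Z$, and suppose that $|\cT|\le\delta/t$ on $M\times(0,1]$. In the chart at $q$ put $U(t)=\cT'(\xi(t))$. Then
\begin{equation}\label{e:Ucont}
\|U(t)-U(0)\|_{-8}\le C(\delta t+\kappa^{1.7}),\qquad 0\le t\le1.
\end{equation}
For $2t_0\le t\le1$ and $k=0,1,2$,
\begin{equation}\label{e:rep}
\big|\nabla^k\cT(q,t)-\partial^k\big(K_t*\chi U(0)\big)(0)\big|\le C(t^2+|H|t^{-N})\delta+Ct^{-N}\kappa^{1.7}.
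\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:chart}, for both choices of $\cT$,
\begin{equation}\label{e:quad}
|\partial^k(\cT-\cT'(\xi))|(s)\le C\lambda^2s^{-1-k/2},\qquad t_0\le s\le1,\ k\le4.
\end{equation}
Write $\partial_s\xi=-2E'(\xi)+Q$, where $Q=2E'(\xi)-2E$. For $s\le t_0$, Lemma \ref{l:Lp} gives $\|E'(\xi(s))\|_{-2}\le C$. The components of $E$ satisfy $\int_0^{t_0}|E_{ij}|\,ds\le C(e^{3\Lambda_{t_0}}-1)$. So \eqref{e:exp} and \eqref{e:quad} give
\begin{equation}\label{e:Q}
\int_0^1\|Q(s)\|_{-2}\,ds\le Ct_0^{1/3}+C\lambda^2|\ln t_0|\le C\kappa^{1.7}.
\end{equation}

Equation \eqref{e:T} is an identity valid for every metric. Its linearization at $g_H$ says that $\cT'(-2E'(\xi))=(\Delta_{\mathbb R^n}+H\mathcal D)\cT'(\xi)$, where $\mathcal D$ is a second order operator with smooth, uniformly bounded coefficients. Hence
\begin{equation}\label{e:Ueq}
(\partial_s-\Delta_{\mathbb R^n})U=J,\qquad J:=H\mathcal DU+\cT'(Q).
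\end{equation}
Put $\delta'=\delta+\kappa^{1.7}$. We have $\|U(s)\|_{-2}\le C\delta'/s$. For $s\ge t_0$ this follows from \eqref{e:quad}, and for $s\le t_0\le\delta'$ from Lemma \ref{l:Lp}. Integrating \eqref{e:Ueq} backwards from $s=1$ and using \eqref{e:Q}, we get first $\|U(s)\|_{-4}\le C\delta'(1+|\ln s|)$, and then
\begin{equation}\label{e:U6}
\|U(s)\|_{-6}\le C\delta',\qquad 0\le s\le1.
\end{equation}
One more integration gives \eqref{e:Ucont}.

Duhamel's formula for $\chi U$ reads
$$\chi U(t)-K_t*\chi U(0)=\int_0^tK_{t-s}*\big(\chi J-2\partial\chi\cdot\partial U-U\Delta_{\mathbb R^n}\chi\big)\,ds .$$
Apply $\partial^k$ and evaluate at $0$. On $D_1\setminus D_{1/2}$, the derivatives of $K_{t-s}$ of order at most $10$ are $O(t)$. So by \eqref{e:U6} the terms with derivatives of $\chi$ contribute at most $C\delta't^2$. For $s\le t/2$ we have $\|K_{t-s}\|_{C^{10}}\le Ct^{-N}$. By \eqref{e:U6} and \eqref{e:Q}, the term $\chi J$ contributes at most $Ct^{-N}(|H|\delta'+\kappa^{1.7})$ on $[0,t/2]$. For $s\ge t/2\ge t_0$, \eqref{e:shi} and \eqref{e:quad} give $\|J\|_{C^2}\le Ct^{-3}(|H|\delta'+\lambda^2)$, and we let $\partial^k$ fall on $\chi J$. Finally, by \eqref{e:quad} and Lemma \ref{l:chart}, $\partial^kU(0,t)$ differs from $\nabla^k\cT(q,t)$ by at most $Ct^{-2}(|H|\delta+\lambda^2)$. This proves \eqref{e:rep}.
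\end{proof}

Combining \eqref{e:rep} with \eqref{e:weak}, we obtain:

\begin{corollary}\label{c:improve}
There is $C_1=C_1(n)$ such that if, in Lemma \ref{l:heat}, $g(0)$ satisfies \eqref{e:hyp} with $\rho\ge10^4$, then for $2t_0\le\theta\le1$,
$$\sup_M|\cT|(\theta)\le C_1(\theta^2+|H|\theta^{-N})\delta+C_1\theta^{-N}(\epsilon_\cT+\kappa^{1.7}),$$
where $\epsilon_Z=\sqrt\epsilon$ and $\epsilon_E=\epsilon$.
\end{corollary}

\section{Proofs of Theorem E and Theorem C}

We prove the following more detailed version of Theorem E.

\begin{theorem}\label{t:smooth}
There are $\epsilon_0,\tau,\kappa_0\in(0,\frac12)$ and $A,C>0$, depending only on $n$, with the following property. Let $(M,g)$ satisfy \eqref{e:hyp} with $|H|\rho^2\le1$ and $0<\epsilon\le\epsilon_0$, and put $T=\tau\rho^2$.

\noindent{\rm(i)} The flow \eqref{e:flow} exists on $[0,T]$, and $t|Z|\le A\sqrt\epsilon\le\kappa_0$ there.

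\noindent{\rm(ii)} If $t|Z|\le\kappa$ on $[0,T]$, where $0<\kappa\le\kappa_0$, then $t|E|\le C(\epsilon+\kappa^{1.7})$ on $[0,T]$. After rescaling $[0,T]$ to $[0,1]$, condition \eqref{e:star} holds.
\end{theorem}

\begin{proof}
We choose the constants in the following order. Fix $\theta\in(0,1)$ with $C_1\theta^2\le\frac1{16}$. Fix $\tau$ so small that $\theta/\tau\ge10^8$, that $C_1\tau\theta^{-N-1}\le\frac1{16}$, and that $\tau/\theta$ lies below the constant in \eqref{e:star}. Fix $\kappa_0$ below that constant, with $2\kappa_0^{6n+6}\le\theta$ and $C_1\theta^{-N}\kappa_0^{0.7}\le\frac1{16}$. We also take $\tau$ and $\kappa_0$ so small that, by \eqref{e:max}, $\sup|\cT|$ grows by a factor less than $2$ on $[\theta,1]$ as long as $|Z|\le\kappa_0/t$ and $|H|\le\tau/\theta$. Finally, put $A=8C_1\theta^{1-N}$, and fix $\epsilon_0$ with $2A\sqrt{\epsilon_0}/\theta\le\kappa_0$.

(i) If the assertion fails, there is a first time $T_1\in(0,T]$ at which $T_1\sup_M|Z|=A\sqrt\epsilon$. Rescale so that $T_1$ becomes $\theta$. Then $|H|\le\tau/\theta$ and $\rho\ge10^4$. Put $\kappa=2A\sqrt\epsilon/\theta$, so that $\sup|Z|(\theta)=\kappa/2$. By \eqref{e:max}, the flow extends to time $1$ with $|Z|\le\kappa$ on $[\theta,1]$. Thus \eqref{e:star} holds. Corollary \ref{c:improve}, with $\cT=Z$ and $\delta=\kappa$, gives
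$$\frac\kappa2\le C_1(\theta^2+|H|\theta^{-N})\kappa+C_1\theta^{-N}(\sqrt\epsilon+\kappa^{1.7})\le\frac\kappa4,$$
a contradiction.

(ii) Let $\delta_0$ be the maximum of $t|E|$ on $M\times[0,\theta T]$. Assume that it is positive and is attained at time $T_1$. Rescale so that $T_1$ becomes $\theta$. Then \eqref{e:star} holds on $[0,1]$, and $\rho\ge10^4$. By \eqref{e:max}, $|E|\le\delta/t$ on $(0,1]$ with $\delta=2\delta_0/\theta$. Corollary \ref{c:improve}, with $\cT=E$, gives
$$\frac\delta2\le\frac\delta8+C_1\theta^{-N}(\epsilon+\kappa^{1.7}).$$
This proves the estimate on $[0,\theta T]$, and \eqref{e:max} extends it to $[0,T]$. The last assertion is clear.
\end{proof}

\begin{proof}[Proof of Theorem E]
We may assume $\epsilon>0$. For $n\ge4$ the statement is Theorem \ref{t:smooth}(i). For $n\le3$ we have $|Z|\le C|E|$. So $\kappa=\sup_{M\times[0,T]}t|Z|$ satisfies $\kappa\le C(\epsilon+\kappa^{1.7})$ by (ii). Since $\kappa\le A\sqrt{\epsilon_0}$, we get $\kappa\le C\epsilon$ after decreasing $\epsilon_0$.
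\end{proof}

\begin{proof}[Proof of Theorem C]
Let $T=\tau\rho^2$. By Lemma \ref{l:balls}(i), $\op{diam}(M,g(T))\le4d$. By Theorem E,
$$\sup_M|\op{Rm}(g(T))|\cdot\op{diam}(M,g(T))^2\le C\epsilon^{2/m}d^2/\rho^2\le Cc^{2/m}.$$
For small $c$, Gromov's almost flat manifold theorem \cite{Gr} shows that $M$ is finitely covered by a nilmanifold, so $\tilde M$ is contractible. By Cheeger-Gromoll \cite{CG}, $(\tilde M,g)$ is the product of a Euclidean space and a compact manifold. The compact factor must be a point, so $g$ is flat.
\end{proof}

\section{The Distance Estimate and Proofs of Theorems A and B}

\subsection*{a. The distance estimate}

In this subsection we assume \eqref{e:star}, and we keep the notation of Section 2. We also assume that
\begin{equation}\label{e:delta}
|E|\le\frac\delta t\ \text{ on }M\times(0,1],\qquad \kappa^{3/2}\le\delta\le1.
\end{equation}
Put $\alpha=1/(5N+15)$ and $G=\sigma g-E$.

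\begin{lemma}\label{l:harnack}
For $0<t\le1$ and every $g(t)$-unit vector $e$,
\begin{align}
E(e,e)&\ge-C\delta\frac{(t+\kappa)^\alpha}t,\label{e:low}\\
E(e,e)&\le\partial_t(t\sigma)-2t\,(\nabla^2_{e,e}G)(e,e)+C\delta\frac{(t+\kappa)^\alpha}t.\label{e:up}
\end{align}
\end{lemma}

\begin{proof}
Put $\theta=(t+\kappa)^\alpha$. If $\theta>1$, both estimates follow from \eqref{e:shi} and \eqref{e:sigma}. So assume $\theta\le1$; then $t\le\theta$ and $2t_0\le\theta$. Choose an orthonormal basis $e_1,\dots,e_n$ of $(T_qM,g(t))$ with $e_n=e$. We first prove \eqref{e:low} and
\begin{equation}\label{e:harn}
t\sum_{i,j<n}\big(2t\nabla_i\nabla_jE_{ij}+\delta_{ij}E_{ij}\big)\ge-C\delta\theta .
\end{equation}
Both $tE(e,e)$ and the left side of \eqref{e:harn} are scale invariant. Rescale $[0,t/\theta]$ to $[0,1]$. The time $t$ becomes $\theta$, and the new $|H|$ is at most $t/\theta$. Work in the chart at $q$ for the rescaled flow, and put $F=K_\theta*\chi\mu$, with $\mu$ from \eqref{e:mu}. Since $t,\kappa\le\theta^{5N+15}$, estimates \eqref{e:rep} and \eqref{e:mu} give, for $k\le2$,
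$$|\nabla^kE(q,\theta)-\partial^kF(0)|\le C\delta\big(\theta^2+t\theta^{-N-1}+\kappa^{1/5}\theta^{-N}\big)\le C\delta\theta^2 .$$
The matrix $F$ is non-negative, which proves \eqref{e:low}.

After a rotation of the chart, the coordinate frame at $0$ differs from the rescaled frame $e_i$ by $O(\lambda)$. This changes the left side of \eqref{e:harn} by at most $C\lambda\delta\le C\delta\theta$. Now \eqref{e:harn} follows from the identity
$$\sum_{i,j<n}\big(2\theta\,\partial_i\partial_jF_{ij}+\delta_{ij}F_{ij}\big)(0)=\frac1{2\theta}\sum_{i,j<n}\int y^iy^jK_\theta(y)\chi(y)\,d\mu_{ij}(y)\ge0 .$$

We return to the original scale. The Bianchi identity $\op{div}E=\frac12d\sigma$ gives
$$\sum_{i,j<n}\nabla_i\nabla_jE_{ij}=\tfrac12\Delta\sigma-(\nabla^2_{e,e}G)(e,e)+O(|\op{Rm}||E|).$$
Also $\sum_{i<n}E_{ii}=\sigma-E(e,e)$. By \eqref{e:sigma}, $\sigma+t\Delta\sigma=\partial_t(t\sigma)+O(t|E|^2+t|E|)$. When we substitute these formulas in \eqref{e:harn} and divide by $t$, the error terms are at most $C\delta(\kappa+t)/t$. This proves \eqref{e:up}.
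\end{proof}

\begin{theorem}\label{t:dist}
Let $t_0\le T\le1$, and put $\omega=\delta(T^\alpha+\kappa^{\alpha/2})$. On $M$ and on each of its Riemannian covers,
\begin{align}
d_T&\le d_0+C\omega(1+d_0),\label{e:d1}\\
d_0&\le d_T+C\Big(\omega+T\sup_M\sigma(T)\Big)(1+d_T).\label{e:d2}
\end{align}
\end{theorem}

\begin{proof}
We first compare $d_0$ with $d_{t_0}$. We claim that
\begin{equation}\label{e:dt0}
d_0\le d_{t_0}+C\kappa^2(1+d_{t_0}),\qquad d_{t_0}\le d_0+C\kappa^2(1+d_0).
\end{equation}
The first inequality follows from Lemma \ref{l:shrink}. For the second, subdivide a minimal geodesic of $g(0)$, and lift each piece to a chart. A chart maps by a local isometry to every cover of $M$. So it suffices to treat the points $0$ and $y$ in a chart, where $d_0(0,y)\le1$.

Put $r=\kappa^2$. Since $\dv_0\le Ce^{n\Lambda_{t_0}}dx$, \eqref{e:exp} gives $\int_{D_{15}}(e^{\Lambda_{t_0}}-1)\,\dv_0\le Ct_0^{1/3}$. By the segment inequality, there are $x'\in B_0(0,r)$, $y'\in B_0(y,r)$ and a minimal $g(0)$-geodesic $\gamma$ between them with
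$$\int_\gamma(e^{\Lambda_{t_0}}-1)\le Cr^{-n}t_0^{1/3}=C\kappa^2 .$$
By \eqref{e:Lam}, $d_{t_0}(x',y')\le d_0(0,y)+C\kappa^2$. Lemma \ref{l:balls}(ii) gives $d_{t_0}(0,x')+d_{t_0}(y,y')\le Cr$. This proves \eqref{e:dt0}.

Note that $\kappa^2\le\omega$ and
\begin{equation}\label{e:int}
\delta\int_{t_0}^T\big((t+\kappa)^\alpha+\lambda+\sqrt t\,\big)\frac{dt}t\le C\omega .
\end{equation}
By \eqref{e:low} and \eqref{e:int}, $g(T)\le e^{C\omega}g(t_0)$. With \eqref{e:dt0} this gives \eqref{e:d1}.

For \eqref{e:d2}, let $\gamma:[0,\ell]\to M$ be a unit speed geodesic of $g(T)$, and let $L(t)$ be its $g(t)$-length. For $t_0\le t\le T$, Lemma \ref{l:chart} gives $|\gamma'|_{g(t)}=1+O(\lambda)$ and $|\nabla^{g(t)}_{\gamma'}\gamma'|\le C\kappa t^{-1/2}$. By \eqref{e:shi}, $|\nabla^kG|\le C\delta t^{-1-k/2}$ for $k\le2$. So, with $e=\gamma'/|\gamma'|_{g(t)}$,
$$t\,(\nabla^2_{e,e}G)(e,e)=\frac d{ds}\Big(t\,(\nabla_{\gamma'}G)(\gamma',\gamma')\Big)+O\Big(\frac{\lambda\delta}t\Big).$$
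The quantity being differentiated is $O(\delta t^{-1/2})$. Integrating \eqref{e:up} along $\gamma$, we get
\begin{align*}
-L'(t)&=\int_0^\ell E(e,e)\,|\gamma'|_{g(t)}\,ds\\
&\le\frac d{dt}\int_0^\ell t\sigma(\gamma(s),t)\,ds+\frac{C\delta}{\sqrt t}+C\ell\delta\,\frac{(t+\kappa)^\alpha+\lambda}t .
\end{align*}
Integrate over $[t_0,T]$, and use $\sigma\ge0$ and \eqref{e:int}. This gives
$$L(t_0)\le\ell+\ell\,T\sup_M\sigma(T)+C\omega(1+\ell).$$
The same holds for lifts of $\gamma$, and \eqref{e:d2} follows from \eqref{e:dt0}.
\end{proof}

\subsection*{b. Proofs of Theorems A and B and Corollary \ref{c:sphere}}

\begin{proof}[Proof of Theorems A and B]
If $H=-1$, constants may depend on $d$. If $\epsilon=0$, then $Z=0$ by Theorem E. So let $0<\epsilon\le c\rho^m$, with $c$ small, and put $T=\tau\rho^2$.

\emph{Step 1. The space form.} By Theorem E, $|Z(T)|\le Cc^{2/m}$. By \eqref{e:max}, the flow extends to time $1$, with $|Z|\le Cc^{2/m}$ on $[T,1]$. By \eqref{e:shi}, $\|Z(1)\|_{C^s}\le Cc^{2/m}$. By Lemma \ref{l:balls}(i), the diameter of $g(T)$, and hence that of $g(1)$, is at most $C$. So Lemma \ref{l:rigid} gives a metric $\bar g$ of constant curvature $H$ with
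\begin{equation}\label{e:gbar}
\|g(1)-\bar g\|_{C^{10}}\le C\|E(1)\|_{C^s}\le C\sup_{M\times[1/2,1]}|E| .
\end{equation}

\emph{Step 2. The sharp bound on $E$.} Let $\delta_1=\sup_{M\times[0,T]}t|E|$. Theorem \ref{t:smooth}, with $\kappa=A\sqrt\epsilon$, gives $\delta_1\le C\epsilon^{0.85}$. By \eqref{e:max} and \eqref{e:shi},
\begin{equation}\label{e:Eall}
|E|+t|\nabla^2E|\le\frac{C\delta_1}{\min\{t,T\}},\qquad 0<t\le1.
\end{equation}
Then \eqref{e:gbar} gives $|Z(1)|\le C\delta_1/T$. Since $|Z|+|H|\le C/t$, \eqref{e:ZE} and \eqref{e:Eall} give $\big|\partial_t|Z|\big|\le C\delta_1/(t\min\{t,T\})$. Integrating backwards from $t=1$, we obtain
$$t|Z|\le C\delta_1(1+|\ln T|)\le C\epsilon^{0.85}|\ln\epsilon|\le\epsilon^{0.8},\qquad 0<t\le T.$$
Here we used $T\ge\tau\epsilon$ and the smallness of $c$. Apply Theorem \ref{t:smooth}(ii) again, now with $\kappa=\epsilon^{0.8}$. Since $\kappa^{1.7}\le\kappa^{3/2}\le\epsilon$, we get $\delta_1\le C\epsilon$. Therefore, after rescaling $[0,T]$ to $[0,1]$,
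\begin{equation}\label{e:final}
\text{\eqref{e:star} and \eqref{e:delta} hold with }\ \kappa=\epsilon^{0.8},\quad \delta=C\epsilon .
\end{equation}

\emph{Step 3. Distances.} The diameters of $g(0)$ and $g(T)$ are at most $C$. By \eqref{e:final} and Theorem \ref{t:dist}, $|d_0-d_T|\le C\epsilon$. By \eqref{e:Eall} and \eqref{e:gbar}, the metrics $g(T)$, $g(1)$ and $\bar g$ agree up to a factor $1+C\epsilon/\rho^2$. Hence $|d_g-d_{\bar g}|\le C\epsilon/\rho^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sphere}]
Let $\epsilon=1-\vol(M)/\vol(S^n_1)$. Both diameters are at most $\pi$, so we may assume $\epsilon<\min\{c(n),\frac12\}$. Bishop's inequality on $\tilde M$ shows that $M$ is simply connected. The Bishop-Gromov comparison gives \eqref{e:hyp} with $\rho=1$. By Theorem A, $M$ is $C\epsilon$-close to $(M,\bar g)=S^n_1$.
\end{proof}

\section{Proof of Theorem D}

In this section $H=-1$, and constants may depend on $d$. For $M$ with $\Ric_g\ge-(n-1)$, put
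$$\epsilon(M)=1-\min_{\tilde x\in\tilde M}\frac{\vol(B_1(\tilde x))}{\svol{-1}1}.$$
By Section 1.a, $M$ satisfies \eqref{e:hyp} with $\rho=1$ and $\epsilon=\epsilon(M)$. So Theorem D follows from Theorem B and the next result.

\begin{theorem}
There are $c(n,d),C(n,d)>0$ such that if $\Ric_g\ge-(n-1)$, $\op{diam}(M)\le d$ and $h(M)\ge n-1-c$, then
$$\epsilon(M)\le C\,(n-1-h(M)).$$
\end{theorem}

\begin{proof}
If not, there are $(M_i,g_i)$ with these bounds on curvature and diameter such that $\epsilon_i=\epsilon(M_i)>0$ and
\begin{equation}\label{e:contra}
h(M_i)\to n-1,\qquad \frac{n-1-h(M_i)}{\epsilon_i}\to0 .
\end{equation}
By \cite[Theorem 4.1]{CRX1}, the covers $\tilde M_i$ converge to $\mathbb H^n$ for any choice of base points. By volume convergence \cite{CC2}, $\epsilon_i\to0$.

The proof of Theorem B, with $\rho=1$, gives flows $g_i(t)$, $t\in[0,1]$, with $|E_i|\le C\epsilon_i/t$. It also gives hyperbolic metrics $\bar g_i$ satisfying \eqref{e:gbar}, and \eqref{e:final} holds on $[0,\tau]$. By \eqref{e:gbar} and \eqref{e:shi}, for each fixed $t\in(0,1]$ and large $i$,
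\begin{equation}\label{e:close}
\|g_i(t)-\bar g_i\|_{C^{10}}\le C(t)\sup_{M_i\times[t/2,1]}|E_i|=O(\epsilon_i).
\end{equation}
The metrics $\bar g_i$ have bounded diameter. After passing to a subsequence and applying diffeomorphisms, we may assume that $M_i=M$ and $\bar g_i\to\bar g$ smoothly. By \eqref{e:shi}, we may also assume that $E_i(t)/\epsilon_i\to F(t)$ in $C^2(M)$, locally uniformly in $t\in(0,1]$. The tensor $F$ solves the linearization of \eqref{e:T} on $(M,\bar g)$, which is
\begin{equation}\label{e:F}
\partial_tF=\Delta F+2F-2(\tr F)\bar g .
\end{equation}

\emph{The initial value of $F$ is non-negative.} Use the charts of Section 2 for the flows on $[0,\tau]$, rescaled to $[0,1]$. They converge to charts of the rescaled $\bar g$. By \eqref{e:final}, $\kappa_i^{1.7}$ and $\lambda_i^2$ are $o(\epsilon_i)$. Divide \eqref{e:mu}, \eqref{e:Ucont} and \eqref{e:quad} by $\epsilon_i$ and pass to the limit. In each limit chart we obtain
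$$\|F(t)-F(t')\|_{-8}\le C(t+t'),\qquad \langle F(t),\varphi\rangle\ge-Ct\|\varphi\|_{C^8},$$
for $0<t,t'\le\tau$ and all non-negative symmetric test tensors $\varphi$ supported in $D_1$. So, as $t\to0$, $F(t)$ converges as a distribution to a non-negative tensor-valued measure $F_0$ on $M$. Let $a\ge0$ be the mass of $\tr F_0$. By \eqref{e:F},
$$\int_M\tr F(t)\,\dv_{\bar g}=ae^{-2(n-1)t}.$$

\emph{The mass $a$ is zero.} Fix $t\in(0,\tau]$. Apply \eqref{e:d1} on the universal cover, and count the points of an orbit of $\pi_1(M)$ in large balls. This gives
$$h(M,g_i)\le\big(1+C\epsilon_i(t^\alpha+o(1))\big)\,h(M,g_i(t)),$$
where $C$ is independent of $t$. By \eqref{e:close} and Lemma \ref{l:entropy},
$$h(M,g_i(t))=n-1-\epsilon_i\frac{ae^{-2(n-1)t}}{2n\vol(M,\bar g)}+o(\epsilon_i).$$
With \eqref{e:contra} we get $ae^{-2(n-1)t}\le Ct^\alpha$. Letting $t\to0$ gives $a=0$, and so $F_0=0$. Expanding $F$ in eigentensors of the self-adjoint elliptic operator in \eqref{e:F}, we conclude that $F\equiv0$.

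\emph{The contradiction.} Fix $t\in(0,\tau]$ again. Since $F\equiv0$, we have $\sup\sigma_i(t)=o(\epsilon_i)$, and \eqref{e:close} gives $\|g_i(t)-\bar g_i\|_{C^0}=o(\epsilon_i)$. By \eqref{e:d2}, every unit ball in $(\tilde M,g_i)$ contains a ball of radius $1-C\epsilon_i(t^\alpha+o(1))$ in $(\tilde M,\bar g_i)=\mathbb H^n$. Moreover,
$$\dv_{g_i}\ge\dv_{g_i(t)}\ge(1-o(\epsilon_i))\,\dv_{\bar g_i}.$$
By the definition of $\epsilon_i$, it follows that $\epsilon_i\le C\epsilon_i(t^\alpha+o(1))$, with $C$ independent of $t$. This is impossible if $t$ is small and $i$ is large.
\end{proof}

\end{document}
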